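\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\CC}{\mathcal C}
\newcommand{\DD}{\mathcal D}
\newcommand{\OO}{\mathcal O}
\newcommand{\mm}{\mathfrak m}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Griff}{\operatorname{Griff}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\Alb}{\operatorname{Alb}}
\newcommand{\alb}{\operatorname{alb}}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\Hom}{\operatorname{Hom}}
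\newcommand{\pr}{\operatorname{pr}}
\newcommand{\tors}{\operatorname{tors}}

\begin{document}

\title{Holomorphic two-forms and torsion in Griffiths groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth complex projective variety with a nonzero holomorphic two-form. We prove that every finite abelian group embeds into the Griffiths group of one-cycles on $X\times C$ for a suitable curve $C$, and into the Albanese kernel of $X$ over the function field of $C$. In particular, a surface has positive geometric genus if and only if its product with some curve has torsion in its Griffiths group. This is a version of Mumford's theorem for torsion cycles.
\end{abstract}

\maketitle

\section{Introduction}

The Griffiths group of a smooth complex projective variety is the group of homologically trivial cycles modulo algebraic equivalence. Griffiths \cite{Gri} showed that it can be nonzero, and Schoen \cite{Scho92} found the first torsion classes in it. Torsion classes with trivial Abel--Jacobi invariant are due to Totaro \cite{Tot} and Soul\'e--Voisin \cite{SV}. Schreieder \cite{Schr-inf} and Alexandrou \cite{Ale} showed that the $n$-torsion subgroup can be infinite. These results concern varieties that are constructed for the purpose. In the opposite direction, Hu--Wu \cite{HW} and Tian--Xu \cite{TX} proved that the Griffiths group of one-cycles on a rationally connected variety is zero.

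For cycles of infinite order there is a general principle: holomorphic forms force such cycles to exist. Mumford \cite{Mum} proved that a surface $S$ with $p_g(S)>0$ has nonzero Albanese kernel. Green--Griffiths--Paranjape \cite{GGP} showed that one transcendental parameter suffices to see this, and Kahn \cite{Kah} showed that $\Griff^2(S\times C)\neq 0$ for suitable curves $C\subset S$. On the other hand, the Albanese kernel over $\C$ is torsion-free by Roitman's theorem \cite{Roi}.

This leaves the question whether a holomorphic two-form also forces the existence of torsion cycles. We show that it always does.

\subsection{Torsion cycles and holomorphic two-forms}

We write $\Griff_1$ for the Griffiths group of one-cycles.

\begin{theorem}\label{thm:main}
Let $X$ be a smooth complex projective variety with $H^0(X,\Omega^2_X)\neq 0$. For any finite abelian group $A$, there is a smooth projective curve $C$ such that $\Griff_1(X\times C)$ contains a subgroup isomorphic to $A$.
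\end{theorem}

No generality assumption is made on $X$, and no prime is excluded. For surfaces the hypothesis is also necessary.

\begin{corollary}\label{cor:surfaces}
For a smooth complex projective surface $S$, the following are equivalent:
\begin{enumerate}
\item $p_g(S)>0$;
\item $\Griff^2(S\times C)_{\tors}\neq 0$ for some smooth projective curve $C$;
\item every finite abelian group embeds into $\Griff^2(S\times C)$ for some smooth projective curve $C$.
\end{enumerate}
\end{corollary}

The corollary applies for instance to every K3 surface, every abelian surface and every smooth surface of degree at least four in $\mathbb P^3$. To our knowledge, the implication (1)$\Rightarrow$(2) was not known even for the class of K3 surfaces.

\subsection{Zero-cycles over function fields of curves}

The same cycles show that Roitman's theorem fails over a field of transcendence degree one over $\C$, for every variety with a two-form and at every prime.

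\begin{theorem}\label{thm:roitman}
Let $X$ be a smooth complex projective variety with $H^0(X,\Omega^2_X)\neq 0$. For any finite abelian group $A$, there is a complex curve with function field $K$ such that $A$ embeds into the kernel of
$$
\alb:\CH_0(X_K)_{\deg 0}\longrightarrow \Alb(X)(K).
$$
\end{theorem}

\begin{remark}
The curve in the above results depends on $A$. We do not settle whether the Griffiths group of a single complex variety can have torsion of unbounded order, nor do we treat holomorphic forms of degree greater than two.
\end{remark}

\subsection{Outline of the argument}

We reduce to a surface $S\subset X$. A family of curves on $S$ over a base $Y$, together with $n$-torsion line bundles on its members, defines a class $\gamma\in H^1(Y,T/n)$, where $T$ is the transcendental part of $H_2(X,\Z)$. If $Y$ is a curve, then $\gamma$ is the Abel--Jacobi invariant of a torsion cycle. To see this we use the description of torsion cycles by coniveau from \cite{MS,Schr-ref}.

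Classes $\gamma$ of large order come from tubes in a Lefschetz pencil. Tubes with rational coefficients were studied by Schnell \cite{Schn}. Schoen \cite{Scho99} used the monodromy of pencils with finite coefficients to study Abel--Jacobi maps over finite fields.

The main difficulty is that the resulting cycles may be algebraically trivial. For instance, if $S$ is an abelian surface, then $T\otimes H^1(C)$ can have a nonzero part of coniveau one. We overcome this by producing a family for which $\gamma$ does not come from the Albanese variety of the base. The family consists of curves that have contact of order $n$ with $n$ members of the pencil. When these members collide, the curve acquires ordinary $n$-fold points and its torsion line bundle becomes a gluing datum. This forces the Albanese map to be constant on the family. The dimension count that we need uses the Horace method \cite{Hir}.

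\section{Notation}\label{sec:notation}

Varieties are integral and quasi-projective over $\C$. Cohomology is singular cohomology and Tate twists are omitted. We identify $\Z/n$ with $\mu_n$ via $\zeta=e^{2\pi i/n}$, and we write $(f)\in H^1(-,\Z/n)$ for the Kummer class of a unit $f$. The subgroup $N^1H^i\subset H^i$ consists of the classes that vanish on a dense Zariski open subset. Restriction to a dense open subset of a smooth variety is injective on $H^1$ with constant coefficients; we use this without further mention.

For a smooth variety $Y$, we denote by $\overline Y$ a smooth projective compactification and by $\alb_Y:Y\to \Alb(Y):=\Alb(\overline Y)$ an Albanese morphism. We recall that a rational map from a smooth variety to an abelian variety is a morphism, and that it contracts all rational curves. A morphism from a product of smooth varieties to an abelian variety is a sum of morphisms from the factors.

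Except in the proof of Corollary \ref{cor:surfaces}, we fix a smooth projective variety $X$ with $H^0(X,\Omega_X^2)\neq 0$. Let $i:S\hookrightarrow X$ be a smooth surface which is a complete intersection of ample divisors, with $S=X$ if $\dim X=2$. Let $T$ be the quotient of $H_2(X,\Z)$ by the subgroup of integral Hodge classes, torsion included. By the Lefschetz hyperplane theorem, there is a surjection
$$
q:H^2(S,\Z)=H_2(S,\Z)\longrightarrow T .
$$
It kills $\NS(S)$ and makes $T$ a Hodge structure of weight two. The group $T$ is free and nonzero. By semisimplicity, it contains no nonzero Hodge class. Finally, we fix an integer $N\geq 1$ that annihilates $H^3(S,\Z)_{\tors}$.

\section{Torsion families and torsion cycles}

\subsection{The class of a torsion family}

\begin{definition}
Let $n\geq 2$. An $n$-torsion family over a smooth variety $Y$ is a pair $(\CC,\rho)$, where $\iota:\CC\hookrightarrow S\times Y$ is an effective divisor that is flat over $Y$ with integral fibres, and $\rho\in H^1(\CC,\Z/n)$.
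\end{definition}

Cup product with the class of $\CC$ in $H^2_{\CC}(S\times Y,\Z/n)$ yields $\iota_\ast\rho\in H^3(S\times Y,\Z/n)$. For $\sigma\in H_1(Y,\Z)$, we have the slant product $\iota_\ast\rho/\sigma\in H^2(S,\Z/n)$. Its $N$-th multiple lies in the subgroup $H^2(S,\Z)/n$. We may thus define
$$
\gamma(\CC,\rho)\in \Hom(H_1(Y,\Z),T/n)=H^1(Y,T/n),\qquad \sigma\longmapsto q\bigl(N\cdot(\iota_\ast\rho/\sigma)\bigr).
$$
This class is compatible with pullback along morphisms of smooth varieties $Y'\to Y$.

\begin{lemma}\label{lem:fibrewise}
The class $\gamma(\CC,\rho)$ depends only on $\CC$ and on the restrictions of $\rho$ to the fibres of $\CC\to Y$.
\end{lemma}

\begin{proof}
Assume that $\rho$ vanishes on all fibres. By proper base change and the Leray spectral sequence, $\rho$ is the pullback of a class $\rho_0\in H^1(Y,\Z/n)$. Then $\iota_\ast\rho/\sigma$ is $\pm\rho_0(\sigma)$ times the class of a fibre of $\CC\to Y$, and $q$ kills that class.
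\end{proof}

\subsection{Comparison to torsion cycles}

The following result goes back to Bloch \cite{Blo} and Merkurjev--Suslin \cite[\S 18]{MS}. In this form it is the case $i=2$ of \cite[Theorem 1.6(2)]{Schr-ref}.

\begin{theorem}\label{thm:lambda}
Let $W$ be a smooth complex projective variety. The Abel--Jacobi map induces an injection
$$
\lambda:\Griff^2(W)_{\tors}\longrightarrow H^3(W,\Q/\Z)/N^1H^3(W,\Q).
$$
Its image consists of the classes of those elements of $N^1H^3(W,\Q/\Z)$ that lift to $H^3(W,\Q)$.
\end{theorem}

\begin{proposition}\label{prop:cycle}
Let $C$ be a smooth projective curve and let $(\CC,\rho)$ be an $n$-torsion family over a dense affine open subset $C^\circ\subset C$. Then there is a class $\xi\in H^2(S,\Z)\otimes H^1(C,\Z)$ such that:
\begin{enumerate}
\item the image of $\xi$ in $H^1(C^\circ,T/n)$ is $\gamma(\CC,\rho)$;
\item there is a homologically trivial torsion cycle $z\in\CH^2(S\times C)$ with $\lambda(z)=\xi/n$.
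\end{enumerate}
\end{proposition}

\begin{proof}
Choose a splitting $H^2(S,\Z)=\NS(S)\oplus T_S$ of abelian groups. By the K\"unneth formula, we can write $N\cdot\iota_\ast\rho=x_0+x_1+x_2$ with
$$
x_0\in H^3(S,\Z/n),\quad x_1\in \NS(S)/n\otimes H^1(C^\circ,\Z),\quad x_2\in T_S/n\otimes H^1(C^\circ,\Z).
$$
The classes $\iota_\ast\rho$ and $x_1$ are supported on divisors. The class $x_0$ vanishes on any affine open subset of $S$. Hence $x_2$ vanishes on a dense open subset of $S\times C$.

Let $c\in C\setminus C^\circ$. The residue of $x_2$ along $S\times\{c\}$ lies in $T_S/n$, and it vanishes on a dense open subset of $S$. Since $N^1H^2(S,\Z/n)=\NS(S)/n$, the residue is zero. It follows that $x_2$ is the restriction of the reduction modulo $n$ of a class $\xi\in T_S\otimes H^1(C,\Z)$. This class satisfies (1).

The image of $\xi/n$ in $H^3(S\times C,\Q/\Z)$ lies in $N^1$. By Theorem \ref{thm:lambda}, it is $\lambda$ of a torsion class in the Griffiths group. That class lifts to a torsion class in $\CH^2(S\times C)$, because the group of algebraically trivial cycles is divisible. This proves (2).
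\end{proof}

\section{Tubes in a Lefschetz pencil}\label{sec:tubes}

We fix a very ample line bundle $L$ on $S$ such that the genus $g$ of the smooth members of $|L|$ exceeds $h^{1,0}(S)$. We further fix a Lefschetz pencil
$$
C_t=\{s_0=t\,s_\infty\},\qquad s_0,s_\infty\in H^0(S,L),
$$
such that $C_\infty=\{s_\infty=0\}$ is smooth. Its base locus $\Sigma$ consists of $d:=L^2$ reduced points. Let $\A^\circ\subset\A^1$ be the set of $t$ for which $C_t$ is smooth. For an \'etale morphism $t:B\to\A^\circ$, we denote by $\CC_B\subset S\times B$ the pullback of the pencil.

\begin{proposition}\label{prop:tubes}
Let $p$ be a prime. There is an integer $c\geq 0$ with the following property. For every power $n\geq 2$ of $p$, there is a connected finite \'etale cover $B\to\A^\circ$ and a class $\rho\in H^1(\CC_B,\Z/n)$ which vanishes on $\Sigma\times B$, such that $\gamma(\CC_B,\rho)$ has order at least $n/p^c$.
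\end{proposition}

\begin{proof}
Fix $t_0\in\A^\circ$ and put
$$
F:=C_{t_0}\setminus\Sigma,\qquad \Lambda:=H_2(S\setminus C_\infty,F;\Z).
$$
We use classical Lefschetz theory, see \cite{Lam} or \cite[Chapters 2 and 3]{Voi}. The group $\Lambda$ is free on the Lefschetz thimbles $\Delta_1,\dots,\Delta_m$. Since $H_2(F)=0$, the kernel of $\partial:\Lambda\to H_1(F,\Z)$ is $H:=H_2(S\setminus C_\infty,\Z)$. The intersection form of $F$ gives an alternating form $\langle x,y\rangle:=\partial x\cdot\partial y$ on $\Lambda$. A loop $\sigma\in\pi_1(\A^\circ,t_0)$ acts on $x\in\Lambda$ by adding the tube that $\partial x$ sweeps out along $\sigma$. By the Picard--Lefschetz formula, the standard generators act as $1\pm E_{\Delta_j}$, where
$$
E_v(x):=\langle x,v\rangle v .
$$

The vanishing homology of $C_{t_0}$ is nonzero by the choice of $L$. It is irreducible under monodromy, its intersection form is nondegenerate, and the vanishing cycles are conjugate up to sign. It follows that the graph which joins $j$ and $l$ whenever $\langle\Delta_j,\Delta_l\rangle\neq 0$ is connected and has an edge. We may assume that $\langle\Delta_2,\Delta_1\rangle\neq 0$.

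\medskip\noindent
\textbf{Step 1.} The closure of the monodromy group contains translations.
\smallskip

Let $\Gamma$ be the closure of the monodromy group in $\operatorname{GL}(\Lambda\otimes\Z_p)$. This is a $p$-adic Lie group, and its Lie algebra $\mathfrak g$ contains the $E_{\Delta_j}$. Consider the closed subset
$$
\Omega:=\{v\in\Lambda\otimes\Q_p\mid E_v\in\mathfrak g\}.
$$
We have
$$
[E_v,E_w]=\langle w,v\rangle\,(E_{v+w}-E_v-E_w).
$$
So if $v,w\in\Omega$ and $\langle v,w\rangle\neq0$, then $\Omega$ contains the plane spanned by $v$ and $w$. Since $\Omega$ is closed, it therefore contains $W+\Q_pv$ whenever it contains a subspace $W$ and a vector $v$ with $\langle W,v\rangle\neq 0$. As the above graph is connected, we get $\Omega=\Lambda\otimes\Q_p$.

The image of $H\otimes\Q$ in $H_2(S,\Q)$ is the orthogonal complement of $[C_\infty]$. Hence there is a class $\eta\in H$ with $q(\eta)\neq 0$. The endomorphism $E_{\Delta_1+\eta}-E_{\Delta_1}=\langle-,\Delta_1\rangle\eta$ lies in $\mathfrak g$ and has square zero. Thus, for some $c_0\geq0$,
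\begin{equation}\label{eq:translation}
1+p^{c_0}\langle-,\Delta_1\rangle\,\eta\ \in\ \Gamma .
\end{equation}

\medskip\noindent
\textbf{Step 2.} Construction of $B$ and $\rho$.
\smallskip

Choose a loop $\sigma$ that acts on $\Lambda/n$ as the element (\ref{eq:translation}). Since $\partial\eta=0$, the class $\partial\Delta_2\in H_1(F,\Z/n)$ is fixed by $\sigma$. The groups
$$
H_1(C_t\setminus\Sigma,\Z/n)\simeq H^1(C_t,\Sigma;\Z/n)
$$
form a finite \'etale cover of $\A^\circ$. Let $B$ be the connected component of $\partial\Delta_2$ in this cover, so that $\sigma$ lifts to a loop in $B$. Since $H^0(C_t,\Sigma;\Z/n)=0$, the tautological section over $B$ defines a class in $H^1(\CC_B,\Sigma\times B;\Z/n)$. Let $\rho$ be its image in $H^1(\CC_B,\Z/n)$.

On the three-manifold obtained by pulling back $\CC_B$ along $\sigma$, the class $\rho$ is Poincar\'e dual to the tube of $\partial\Delta_2$. Up to sign, $\iota_\ast\rho/\sigma$ is therefore the image in $H_2(S,\Z/n)$ of
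$$
\sigma\Delta_2-\Delta_2=p^{c_0}\langle\Delta_2,\Delta_1\rangle\,\eta\ \in\ H_2(S\setminus C_\infty,\Z/n)\subset\Lambda/n .
$$
Thus $\gamma(\CC_B,\rho)(\sigma)$ is the reduction modulo $n$ of $\pm Np^{c_0}\langle\Delta_2,\Delta_1\rangle q(\eta)$. This is a nonzero element of $T$ which does not depend on $n$, up to sign. The proposition follows.
\end{proof}

\section{Curves with many ordinary multiple points}\label{sec:multiple}

We keep the notation of Section \ref{sec:tubes}. We fix an integer $n\geq 2$ and a point $o\in C_\infty\setminus\Sigma$ with ideal sheaf $\mm_o$. For $k\geq1$, we put $r:=kd$. We denote by $\Conf$ the variety of ordered $r$-tuples $Z=(P_1,\dots,P_r)$ of distinct points of $S\setminus\{o\}$, and by $I_Z$ the ideal sheaf of the underlying set.

\subsection{Vanishing results}

\begin{lemma}\label{lem:vanishing}
For $k\gg0$, the following holds.
\begin{enumerate}
\item For general $Z\in\Conf$, we have $H^1(S,\mm_oI_Z^{n+1}\otimes L^{kn})=0$.
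\item Let $t\in\A^\circ$ and let $Z\in\Conf$ have exactly $e\leq 3g$ points outside $C_t$. Then $h^1(S,\mm_oI_Z^{n}\otimes L^{kn})\leq g$, and this number is zero if $e\geq 2g-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $C\in|L|$ be smooth and let $Z'\subset C$ be a finite set. Let $\mathfrak a$ be the ideal sheaf of a finite subscheme disjoint from $C$. For $m\geq1$ there is an exact sequence
$$
0\longrightarrow\mathfrak aI_{Z'}^{m-1}\otimes L^{-1}\longrightarrow\mathfrak aI_{Z'}^{m}\longrightarrow\OO_C(-mZ')\longrightarrow0 .
$$
By induction, we get
\begin{equation}\label{eq:horace}
h^1(\mathfrak aI_{Z'}^{m}\otimes L^{l})\leq h^1(\mathfrak a\otimes L^{l-m})+\sum_{j=0}^{m-1}h^1\bigl(C,L^{l-j}(-(m-j)Z')\bigr).
\end{equation}
Since $L$ is very ample, the first term on the right vanishes once $l-m$ is large in terms of the colength of $\mathfrak a$.

For (1), it suffices by semicontinuity to find one such $Z$. Take two smooth members of $|L|$ that avoid $o$. Put at most $(r+1)/2$ points of $Z$ on each, away from their intersection. We apply (\ref{eq:horace}) with $m=n+1$ to each of the two curves in turn. All line bundles on curves that occur have degree at least
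$$
(kn-2n-1)d-(n+1)(kd+1)/2 .
$$
As $n\geq2$, this exceeds $2g-2$ for $k\gg0$, which proves (1).

For (2), we apply (\ref{eq:horace}) with $C=C_t$, $Z'=Z\cap C_t$, $m=n$ and $l=kn$. The colength of $\mathfrak a$ is bounded independently of $k$. The $j$-th line bundle has degree
$$
(kn-j)d-(n-j)(kd-e)=jd(k-1)+(n-j)e .
$$
For $k\gg0$, only $j=0$ can contribute. The corresponding line bundle has degree $ne\geq0$. So its $h^1$ is at most $g$, and it vanishes if $e\geq 2g-1$.
\end{proof}

\subsection{Cyclic torsors}

Let $\mathbb P$ be the projective space of curves in $|L^{kn}|$ through $o$, and let $\mathbb P^\circ\subset\mathbb P$ be the open subset of integral curves. The universal curve over $\mathbb P^\circ$ has the section $o$. Its relative Picard scheme therefore exists, is smooth and separated, and carries a Poincar\'e bundle that is rigidified along $o$, see \cite{Kle}. Let
$$
\mathcal J\longrightarrow\mathbb P^\circ
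$$
be its $n$-torsion subgroup. This scheme is separated, \'etale and of finite type over $\mathbb P^\circ$, so its connected components are smooth varieties. Its points are the pairs $(C',\rho')$ with $C'\in\mathbb P^\circ$ and $\rho'\in\Pic(C')[n]=H^1(C',\Z/n)$.

Over $\mathcal J$, the $n$-th power of the Poincar\'e bundle is trivial. Hence each connected component $Y$ of $\mathcal J$ carries a tautological $n$-torsion family. We denote its class by
$$
\gamma_Y\in H^1(Y,T/n).
$$

\begin{definition}
Let $Z\in\Conf$. A point $(C',\rho')\in\mathcal J$ is cyclic at $Z$ if the following holds:
\begin{itemize}
\item $C'$ has an ordinary $n$-fold point at each $P\in Z$;
\item the torsor $\rho'$ has a section over $C'\setminus Z$ whose limits along the $n$ branches at any $P\in Z$ are the $n$ distinct points of the fibre over $P$.
\end{itemize}
\end{definition}

\begin{proposition}\label{prop:cyclic}
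Let $k\gg0$ and let $Y$ be a connected component of $\mathcal J$. Consider the points of $Y$ that are cyclic at some $Z\in \Conf$ with $Z\subset C_t$ for some $t\in\A^\circ$. Then $\alb_Y$ takes only finitely many values on these points.
\end{proposition}

\begin{proof}
Let $R\subset\Conf\times\mathbb P$ be the closed subset of pairs $(Z,C')$ such that $C'$ has multiplicity at least $n$ at each point of $Z$. It is locally defined by $\nu:=rn(n+1)/2$ equations. Its fibre over $Z$ is a linear space of dimension at most
\begin{equation}\label{eq:fibre}
\dim\mathbb P-\nu+h^1(\mm_oI_Z^n\otimes L^{kn}).
\end{equation}
Let $\Conf^0\subset\Conf$ be the open subset where the last summand vanishes. It is nonempty by Lemma \ref{lem:vanishing}, and $R$ is a projective bundle over it. Let $R_0\subset R$ be the closure of that bundle.

\medskip\noindent
\textbf{Step 1.} If $(Z,C')\in R$ and $Z\subset C_t$ with $t\in\A^\circ$, then $(Z,C')\in R_0$.
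\smallskip

We may assume that $r>3g$. Let $M\subset\Conf$ be the smooth subvariety defined by $P_j\in C_t$ for all $j>3g$, and let $R_M\subset R$ be its preimage. Every irreducible component of $R_M$ has dimension at least $\dim M+\dim\mathbb P-\nu$.

By Lemma \ref{lem:vanishing}(2), a point of $M\setminus\Conf^0$ has at least $g+2$ of its first $3g$ entries on $C_t$. Hence $M\setminus\Conf^0$ has codimension at least $g+2$ in $M$. By the same lemma, the last summand of (\ref{eq:fibre}) is at most $g$ on $M$. So no component of $R_M$ lies over $M\setminus\Conf^0$. It follows that $R_M\subset R_0$, as we want.

\medskip\noindent
\textbf{Step 2.} Numbering the branches.
\smallskip

Let $R_0^\circ\subset R_0$ be the open subset where $C'$ is integral and has an ordinary $n$-fold point at each point of $Z$. If it is empty, there is nothing to prove by Step 1. Otherwise, let $\widetilde R\to R_0^\circ$ be the finite \'etale cover that parametrizes numberings of the $n$ branches at each point of $Z$.

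Let $\Conf^1\subset\Conf^0$ be the dense open subset where the vanishing in Lemma \ref{lem:vanishing}(1) holds. Over $\Conf^1$, the $n$-jets of sections of $\mm_o\otimes L^{kn}$ at the points of $Z$ can be prescribed arbitrarily. We may therefore first choose the numbered tangent directions, and then the curve in a linear space of constant dimension. Hence the part of $\widetilde R$ over $\Conf^1$ is an open subset of a tower of projective bundles over $\Conf^1$. Since every component of $\widetilde R$ dominates $R_0^\circ$, it follows that $\widetilde R$ is irreducible.

We define a $\mu_n$-torsor on the universal curve over $\widetilde R$ by gluing. Take the trivial torsor on the complement of the $r$ singular sections, and the trivial torsor on small analytic neighbourhoods of these sections. Glue them by $\zeta^j$ along the $j$-th branch. The result is algebraic by the Riemann existence theorem, and so it defines a morphism
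$$
\kappa:\widetilde R\longrightarrow\mathcal J .
$$
This morphism is invariant under permutations of $P_1,\dots,P_r$. By Step 1, each point in the proposition is the image of a point of $\widetilde R$ over the corresponding $Z$. As $\widetilde R$ is connected, we may assume that $\kappa(\widetilde R)\subset Y$.

\medskip\noindent
\textbf{Step 3.} Conclusion.
\smallskip

By the description of $\widetilde R$ over $\Conf^1$, the morphism $\alb_Y\circ\kappa$ factors on a dense open subset through a morphism $S^r\to\Alb(Y)$, which is symmetric. So there are $c\in\Alb(Y)$ and a homomorphism $\psi:\Alb(S)\to\Alb(Y)$ with
$$
\alb_Y\circ\kappa=c+\psi\Bigl(\sum_{j=1}^r\alb_S(P_j)\Bigr).
$$
Both sides are morphisms on the irreducible variety $\widetilde R$, so the identity holds everywhere.

Assume now that $Z\subset C_t$. The integral curves $C'$ and $C_t$ are distinct, and $C'\cdot C_t=knd=nr$. Their intersection cycle is therefore $n\sum_j P_j$. Its class $kn\,c_1(L)^2\in\CH_0(S)$ does not depend on $Z$. Hence $\sum_j\alb_S(P_j)$ lies in a fixed coset of $\Alb(S)[n]$, which concludes the proof.
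\end{proof}

\section{A torsion family whose class does not lift}

For a smooth variety $Y$, the natural map $H^1(\overline Y,T)\otimes\Q/\Z\to H^1(Y,T\otimes\Q/\Z)$ is injective. We put
$$
Q(Y):=\frac{H^1(Y,T\otimes\Q/\Z)}{H^1(\overline Y,T)\otimes\Q/\Z},
$$
and note that $Q(Y\times Y')=Q(Y)\oplus Q(Y')$. We regard $H^1(Y,T/n)$ as the $n$-torsion subgroup of $H^1(Y,T\otimes\Q/\Z)$. The classes that vanish in $Q(Y)$ are exactly the pullbacks from $\Alb(Y)$.

\begin{proposition}\label{prop:key}
Let $n\geq2$. Let $t:B\to\A^\circ$ be \'etale with $B$ connected, and let $\rho\in H^1(\CC_B,\Z/n)$ be a class which vanishes on $\Sigma\times B$. Then for $k\gg0$ there is a connected component $Y$ of $\mathcal J$ such that the order of $\gamma_Y$ in $Q(Y)$ is divisible by the order of $\gamma(\CC_B,\rho)$ in $H^1(B,T/n)$.
\end{proposition}

\begin{proof}
We are free to shrink $B$. Fix a section $h\in H^0(S,L)$ that has no zero on $\Sigma\cup\{o\}$.

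\medskip\noindent
\textbf{Step 1.} A curve with contact of order $n$ along one member of the pencil.
\smallskip

Let $K=\C(B)$ and let $C_K$ be the generic fibre of $\CC_B$. On $C_K$, the class $\rho$ is given by a line bundle $M$ with an isomorphism $M^n\simeq\OO$. The torsor $\rho$ is trivial on $\Sigma$, hence on the thickening $\Sigma':=\{s_\infty^{n-1}=0\}\subset C_K$. So there is a section $e$ of $M|_{\Sigma'}$ with $e^n=1$.

For $k\gg0$, there is a section $a\in H^0(C_K,M\otimes L^k)$ that restricts to $e\,h^k$ on $\Sigma'$. By Bertini's theorem, we may assume that its zero scheme is reduced. The section $a^n-h^{kn}$ of $L^{kn}$ on $C_K$ is divisible by $s_\infty^{n-1}$. Since $H^1(S,L^{kn-n})=0$ for $k\gg0$, the quotient lifts to an element $w\in H^0(S,L^{kn-n+1})\otimes K$.

After shrinking $B$, all of this spreads out over $B$. We then have
\begin{equation}\label{eq:contact}
h^{kn}+s_\infty^{n-1}w=a^n\qquad\text{on }\CC_B ,
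\end{equation}
and $a$ has exactly $r=kd$ zeros on each fibre, all simple and outside $\Sigma$. The Kummer class $(a^n/h^{kn})$ agrees generically with $\pm\rho$.

\medskip\noindent
\textbf{Step 2.} Interpolation between $n$ members.
\smallskip

Let $U\subset B^n$ be the set of $(b_1,\dots,b_n)$ such that $t(b_j)=t(b_l)$ implies $b_j=b_l$. It is open because $t$ is \'etale, and it contains the small diagonal. Write $t_j:=t(b_j)$. The map $t$ sends the universal divisor $\mathcal Z=\sum_j b_j\subset B\times U$ isomorphically onto
$$
\Bigl\{\prod_j(\tau-t_j)=0\Bigr\}\subset\A^1\times U,
$$
where $\tau$ is the coordinate on $\A^1$. Indeed, it is a closed immersion between finite flat $U$-schemes of degree $n$. Hence $w|_{\mathcal Z}$ is represented by a unique polynomial $W(\tau)$ of degree at most $n-1$ with coefficients in $H^0(S,L^{kn-n+1})\otimes\OO(U)$.

We define sections of $L^n$ and $L^{kn}$ on $S\times U$ by
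$$
f:=\prod_{j=1}^n(s_0-t_js_\infty),\qquad u:=h^{kn}+s_\infty^{n-1}\,W(s_0/s_\infty)+(\theta h^{kn-n}+v)\,f .
$$
Here $v\in H^0(S,\mm_o\otimes L^{kn-n})$ will be chosen below. The function $\theta\in\OO(U)$ is determined by the condition that $u$ vanishes along $\{o\}\times U$; it exists because $h$ and $f$ have no zero there. Both sections are symmetric in $b_1,\dots,b_n$. Put
$$
\DD:=\{f=0\},\qquad\CC':=\{u=0\}.
$$

Since $n\geq 2$, we have $u=h^{kn}\neq0$ along $\Sigma\times U$. Away from $\Sigma\times U$, the divisor $\DD$ is $(S\setminus C_\infty)\times_{\A^1}\mathcal Z$, and so it maps to $\CC_B$. By (\ref{eq:contact}), the restriction of $u$ to it is the pullback of $a^n$. Near a point of $\CC'\cap\DD$, we trivialize the line bundles and lift the pullback of $a$ to a function $\tilde a$ on $S\times U$. Then
\begin{equation}\label{eq:local}
u=\varepsilon\,\tilde a^{\,n}+c\,f
\end{equation}
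for a unit $\varepsilon$ and a regular function $c$.

Fix a point $(b,\dots,b)$ of the small diagonal. Over this point we have $f=s^n$ with $s:=s_0-t(b)s_\infty$. Changing $v$ changes $c$ by the same amount. So for general $v$, the function $c$ does not vanish at the $r$ points of $\CC'\cap\DD$ in this fibre.

Moreover, the linear system spanned by $u$ and $s^n\cdot H^0(\mm_o\otimes L^{kn-n})$ has finite base locus, and the associated rational map has two-dimensional image. So for general $v$, the fibre of $\CC'$ over $(b,\dots,b)$ is integral by Bertini's theorem.

We fix such a section $v$. We replace $U$ by a symmetric open neighbourhood of $(b,\dots,b)$ over which the fibres of $\CC'$ are integral and the functions $c$ are units along $\CC'\cap\DD$.

\medskip\noindent
\textbf{Step 3.} A torsor on $\CC'$.
\smallskip

By (\ref{eq:local}), $f$ is a unit times $\tilde a^{\,n}$ on $\CC'$, locally along $\CC'\cap\DD$. Another choice of $\tilde a$ differs from a unit multiple of $\tilde a$ by a multiple of $f$. As $n\geq2$, it generates the same ideal on $\CC'$ near $\CC'\cap\DD$. The functions $\tilde a$ thus define a Cartier divisor $E$ on $\CC'$ with $nE=\DD|_{\CC'}$.

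The sections of $L(-E)$ whose $n$-th power is $f$ form a $\mu_n$-torsor $\rho'$ on $\CC'$. Generically, it is the Kummer class $(f/h^n)$. The pair $(\CC',\rho')$ defines a symmetric morphism
$$
\mu:U\longrightarrow Y
$$
to a connected component $Y$ of $\mathcal J$.

\medskip\noindent
\textbf{Step 4.} The morphism $\alb_Y\circ\mu$ is constant.
\smallskip

Let $(b,\dots,b)\in U$ be any point of the small diagonal, and let $Z\subset C_{t(b)}$ be the zero set of $a$. With $s$ as above, $\tilde a$ and $s$ are local coordinates of $S$ at each $P\in Z$. By (\ref{eq:local}), the fibre $C'$ of $\CC'$ has the local equation
$$
\varepsilon\,\tilde a^{\,n}+c\,s^n=0 .
$$
This is an ordinary $n$-fold point. The limits of $s/\tilde a$ along its branches are the $n$ distinct $n$-th roots of $-\varepsilon(P)/c(P)$.

Now $s$ is a section of $\rho'$ over $C'\setminus Z$. Near $P$, the torsor is $\{z^n=-\varepsilon/c\}$, and this section is $z=s/\tilde a$. So $\mu(b,\dots,b)$ is cyclic at $Z$. By Proposition \ref{prop:cyclic}, $\alb_Y\circ\mu$ is therefore constant on the small diagonal.

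On the other hand, $\alb_Y\circ\mu$ extends to a symmetric morphism on $B^n$. Up to a constant it is thus of the form $\sum_j\varphi(b_j)$ for a morphism $\varphi:B\to\Alb(Y)$. We have just seen that $n\varphi$ is constant. Hence $\varphi$ is constant, as we want.

\medskip\noindent
\textbf{Step 5.} We have
\begin{equation}\label{eq:reciprocity}
\mu^\ast\gamma_Y=\pm\sum_{j=1}^n\pr_j^\ast\gamma(\CC_B,\rho)\ \in\ H^1(U,T/n).
\end{equation}

By Lemma \ref{lem:fibrewise}, the left hand side is $\gamma(\CC',\rho')$. We may restrict to the open subset $U'\subset U$ where the $t_j$ are distinct. Let $G\subset S\times U'$ be the reduced divisor $\{fuh=0\}$, and consider
$$
(f/h^n)\cup(u/h^{kn})\ \in\ H^2((S\times U')\setminus G,\Z/n).
$$
Its residue in $H^3_G(S\times U',\Z/n)$ maps to zero in $H^3(S\times U',\Z/n)$. Cohomology with supports in codimension at least two vanishes in degrees below four. So the residue is determined by its values at the generic points of $G$, which are given by the tame symbol. Up to one overall sign, they are as follows:
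\begin{itemize}
\item along $\{s_0=t_js_\infty\}$, the class $(u/h^{kn})$, which is the pullback of $(a^n/h^{kn})$ via $\pr_j$;
\item along $\CC'$, the class $-(f/h^n)=-\rho'$;
\item along $\{h=0\}$, zero, because both functions have order divisible by $n$ there.
\end{itemize}
Taking slant products yields (\ref{eq:reciprocity}).

\medskip

To conclude, let $m$ be the order of $\gamma_Y$ in $Q(Y)$. Then $m\gamma_Y$ is a pullback from $\Alb(Y)$, and so $m\,\mu^\ast\gamma_Y=0$ by Step 4. The group $H^1(B^n,T/n)=\bigoplus_j\pr_j^\ast H^1(B,T/n)$ injects into $H^1(U,T/n)$. Hence (\ref{eq:reciprocity}) implies $m\,\gamma(\CC_B,\rho)=0$. This proves the proposition.
\end{proof}

\section{Proof of main results}

\subsection{Restriction to a very general curve}

\begin{lemma}\label{lem:curve}
Let $Y$ be a smooth variety of dimension at least two. There is a smooth projective curve $C\subset\overline Y$ that meets $Y$, such that:
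\begin{enumerate}
\item $\pi_1(C\cap Y)\to\pi_1(Y)$ is surjective;
\item $V:=H^1(C,\Z)/H^1(\overline Y,\Z)$ is torsion-free, and no nonzero rational class of the weight three Hodge structure $T\otimes V$ lies in $F^1$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the Lefschetz theorems, we may replace $\overline Y$ by a general complete intersection surface. A general member $C$ of a very ample linear system on $\overline Y$ satisfies (1). In particular $H_1(C,\Z)\to H_1(\overline Y,\Z)$ is surjective, and so $V$ is torsion-free. As $C$ varies, $V_\Q$ is the local system of vanishing cohomology, whose monodromy is absolutely irreducible, cf.\ \cite[\S 3.2.3]{Voi}.

For $x\in T_\Q\otimes V_\Q$, the condition $x\in F^1$ defines an analytic subset of the universal cover of the parameter space. The classes $x$ for which this subset is everything form a monodromy invariant subspace. It is thus of the form $T'\otimes V_\Q$ for a subspace $T'\subset T_\Q$.

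We may assume that $V\neq0$. Every nonzero class in $V_\Q$ has nonzero $(0,1)$-part, so every class in $T'$ has zero $(0,2)$-part. Hence $T'$ consists of Hodge classes, and $T'=0$. As there are only countably many $x$, a very general $C$ satisfies (2).
\end{proof}

Let $C$ be as in the lemma. The K\"unneth formula and Poincar\'e duality on $C$ give a morphism of Hodge structures $H_3(X\times C,\Z)\to T\otimes V$, up to a Tate twist. We compose the Abel--Jacobi map with the induced map of intermediate Jacobians and obtain
$$
\Phi:\CH_1(X\times C)_{\hom}\longrightarrow J(T\otimes V).
$$
The torsion subgroup of the target is $T\otimes V\otimes\Q/\Z$.

\begin{lemma}\label{lem:Phi}
The map $\Phi$ vanishes on algebraically trivial cycles, and on homologically trivial cycles that are supported on finitely many fibres of $X\times C\to C$.
\end{lemma}

\begin{proof}
The Abel--Jacobi images of algebraically trivial cycles lie in the subtorus attached to a sub-Hodge structure of level at most one, see \cite[Chapter 8]{Voi}. The image of that sub-Hodge structure in $T_\Q\otimes V_\Q$ lies in $F^1$, and so it is zero by Lemma \ref{lem:curve}.

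A cycle as in the second assertion is algebraically equivalent to $z\times\{c\}$, where $c\in C$ and $z$ is a homologically trivial one-cycle on $X$. The Abel--Jacobi invariant of $z\times\{c\}$ comes from the K\"unneth component $H_3(X)\otimes H_0(C)$, which maps to zero in $T\otimes V$.
\end{proof}

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:roitman}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $A\neq0$. Write $A=\bigoplus_{j=1}^l\Z/m_j$ with prime powers $m_j>1$. We apply Proposition \ref{prop:tubes} to a large power $n_j$ of the prime dividing $m_j$, and then Proposition \ref{prop:key}. This gives an $n_j$-torsion family over a smooth variety $Y_j$, of dimension at least two, whose class has order divisible by $m_j$ in $Q(Y_j)$.

We pull these families back to $Y:=Y_1\times\dots\times Y_l$ and denote their classes by $\gamma_1,\dots,\gamma_l$. They generate a finite subgroup $A'\subset Q(Y)=\bigoplus_jQ(Y_j)$ which contains a copy of $A$.

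Let $C\subset\overline Y$ be as in Lemma \ref{lem:curve}, and let $C^\circ\subset C\cap Y$ be a dense affine open subset. We apply Proposition \ref{prop:cycle} to the restrictions of our families to $C^\circ$. This yields classes $\xi_j\in H^2(S,\Z)\otimes H^1(C,\Z)$ and homologically trivial torsion cycles $z_j\in\CH^2(S\times C)$ with $\lambda(z_j)=\xi_j/n_j$.

The subspace $N^1H^3(S\times C,\Q)$ lies in $F^1$, and so it maps to zero in $T_\Q\otimes V_\Q$. Moreover, the Abel--Jacobi map commutes with the pushforward along $i\times\operatorname{id}$, which we denote by $i_\ast$. Hence $\Phi(i_\ast z_j)$ is the image of $\xi_j/n_j$ in
$$
T\otimes V\otimes\Q/\Z=\frac{H^1(C,T)\otimes\Q/\Z}{H^1(\overline Y,T)\otimes\Q/\Z}\ \subset\ \frac{H^1(C^\circ,T\otimes\Q/\Z)}{H^1(\overline Y,T)\otimes\Q/\Z}.
$$
By Proposition \ref{prop:cycle}(1), this is the restriction of $\gamma_j$. By Lemma \ref{lem:curve}(1), $Q(Y)$ injects into the group on the right. So the cycles $i_\ast z_j$ generate a finite group $\mathcal G\subset\CH_1(X\times C)_{\hom}$ with
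$$
\Phi(\mathcal G)\simeq A'.
$$

By Lemma \ref{lem:Phi}, $\Phi$ factors through $\Griff_1(X\times C)$. Thus $A$ is a subquotient of the image of $\mathcal G$ in $\Griff_1(X\times C)$. A subquotient of a finite abelian group is isomorphic to a subgroup, and so the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:roitman}]
We keep the above notation and put $K=\C(C)$. Fix a point $c\in C$. For $z\in\mathcal G$, let $z_c\in\CH_0(X)$ be its restriction to $X\times\{c\}$. This is a torsion class, hence of degree zero, and so $z_c\times C$ is algebraically trivial. Replacing each $z$ by $z-z_c\times C$, we may assume that $z_c=0$ for all $z\in\mathcal G$. By Lemma \ref{lem:Phi}, this does not change $\Phi(\mathcal G)$.

For $z\in\mathcal G$, the restriction $z_K\in\CH_0(X_K)$ to the generic fibre is torsion. Its Albanese image is a morphism $C\to\Alb(X)$ with values in the torsion points. This morphism is constant and it vanishes at $c$. Hence $z_K$ lies in the Albanese kernel.

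If $z_K=0$, then $z$ is represented by a cycle on finitely many fibres, and $\Phi(z)=0$ by Lemma \ref{lem:Phi}. So the image of $\mathcal G$ in the Albanese kernel surjects onto $A'$. It therefore contains a copy of $A$.
\end{proof}

\subsection{Proof of Corollary \ref{cor:surfaces}}

\begin{proof}[Proof of Corollary \ref{cor:surfaces}]
Theorem \ref{thm:main} gives (1)$\Rightarrow$(3), and (3)$\Rightarrow$(2) is clear.

To prove (2)$\Rightarrow$(1), assume that $p_g(S)=0$. Then $H^2(S,\Q)$ is spanned by divisor classes. So for any curve $C$, each of the three K\"unneth components
$$
H^3(S)\otimes H^0(C),\qquad H^2(S)\otimes H^1(C),\qquad H^1(S)\otimes H^2(C)
$$
of $H^3(S\times C,\Q)$ lies in $N^1$. By Theorem \ref{thm:lambda}, $\Griff^2(S\times C)_{\tors}=0$. This concludes the proof.
\end{proof}

\end{document}
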